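\documentclass[a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\ab}{\mathrm{ab}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[teo]{Definition}
\newtheorem{exam}[teo]{Example}

\title{The relation module does not bound the number of relators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $N$ we construct a finitely presented group on $8$ generators whose relation module is generated by $111$ elements, but all of whose presentations have more than $N$ relators. These groups are torsion-free and virtually embed in right-angled Artin groups. They arise as finite cyclic covers of the product of a hyperbolic group and a free group.
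\end{abstract}

\maketitle

\section{Introduction}
A character $\chi:G\to\ZZ$ determines a cocyclic subgroup $\ker\chi$ and a sequence of finite cyclic covers $\chi^{-1}(m\ZZ)$. Much of what is known about presentations of these subgroups comes from homology. For Artin kernels, the homology was studied by Papadima and Suciu~\cite{PS} in the right-angled case, and by Blasco-Garc\'ia, Cogolludo-Agust\'in and Mart\'inez-P\'erez~\cite{BCM} for even Artin groups of FC-type, where it is used to obstruct finite presentability. Behind these computations lies the question of how far homology controls presentations.

If $G=\Phi/R$ with $\Phi$ free of finite rank, the homological lower bounds for the number of relators all pass through the \emph{relation module} $R_\ab=R/[R,R]$. Bestvina and Brady~\cite{BB} found right-angled Artin kernels that are not finitely presented although $R_\ab$ is finitely generated. Bridson and Tweedale~\cite{BT} proposed a counterpart of this among finitely presented groups. They showed that the finite cyclic covers attached to such a kernel have a bounded number of generators and relation modules with a bounded number of generators. They conjectured that the number of relators of these covers is unbounded.

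Until recently it was not known whether the number of relators of a finitely presented group could exceed the number of generators of $R_\ab$ at all. This is the \emph{relation gap problem}, see~\cite{Harlander}. Bartholdi, Bridson, Mikhailov and Nicholson~\cite{BBMN} settled it with two-relator groups that have cyclic relation module and are not one-relator groups. Counterexamples to the closely related $D(2)$ problem of Wall appear in~\cite{OpenAI,Ivanov}. The existence of a gap still leaves open whether the number of relators is bounded by \emph{some} function of the number of generators of $\Phi$ and of $R_\ab$.

In this paper we prove that there is no such function. For each $h\geq2$ we construct a torsion-free hyperbolic group $\Gamma$ and a character $\chi$ of $\Gamma\times F_2$. The covers $G_m=\chi^{-1}(m\ZZ)$ can be written as $\Phi/R$ with $\Phi$ of rank $8$, and
\begin{equation}\label{eq:intro}
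\begin{gathered}
R_\ab\text{ is generated by }105+6\lceil m/h^4\rceil\text{ elements, whereas}\\
\#\text{relators}-\#\text{generators}\ \geq\ \frac{m}{16(h+1)^2}-2
\end{gathered}
\end{equation}
in every finite presentation of $G_m$. For $m=h^4$ the first number is $111$, and the second tends to infinity with $h$. The groups $G_m$ have finite $3$-dimensional classifying spaces and virtually embed in right-angled Artin groups. So the behavior predicted in~\cite{BT} does occur. We do not prove the conjecture of~\cite{BT} itself, which concerns the covers of one fixed right-angled Artin group.

The sections are arranged as follows. In \S\ref{sec:prelim} we fix notation and define the groups $G_m$. In \S\ref{sec:upper} we obtain the first half of~\eqref{eq:intro} from a computation with derivations of $\SL_n(\FF_q[x^{\pm1}])$. The second half requires an invariant that is not homological. We use the dimension of a variety of Frobenius-semilinear representations. Applied directly, Krull's height theorem can never detect more relators than there are generators. For this reason we prove in \S\ref{sec:krull} a stronger inequality, Theorem~\ref{teo:shift}, for systems of equations invariant under a free group. In \S\ref{sec:main} it is turned into a lower bound for the number of relators of any product $K\times F_\ell$ (Theorem~\ref{teo:product}), and the main result, Theorem~\ref{teo:main}, follows. We close with an application to $D(2)$ complexes of fixed Euler characteristic and with an example.

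Some of the ideas have antecedents. Possible links between relation gaps and generators of augmentation ideals are discussed in~\cite{Harlander}. The use of a large finite group to pack many relations into a few is in the spirit of~\cite{GKKL}. Borisov and Sapir~\cite{BS} studied mapping tori through representations on which an endomorphism acts as Frobenius. The alternating count over balls in \S\ref{sec:krull} is modelled on Bowen's $f$-invariant~\cite{Bowen}, and the use of Koszul complexes there was suggested by Wiebe's lemma~\cite{Wiebe}.

\section{Preliminaries}\label{sec:prelim}
Modules are left modules. We write $\mu(M)$ for the least number of generators of a module $M$, and $F_\ell$ for the free group of rank $\ell$.

\subsection{Presentations and relation modules}
For a finitely presented group $G$, let $e(G)$ be the minimum of $1-d+r$ over all presentations of $G$ with $d$ generators and $r$ relators. Passing to covers of presentation complexes gives
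\begin{equation}\label{eq:index}
e(G')\leq [G:G']\,e(G)
\end{equation}
for every subgroup $G'$ of finite index.

Let $I_G$ be the augmentation ideal of $\ZZ G$. For $K\leq G$, the left ideal $\ZZ G\, I_K\cong\ZZ G\otimes_{\ZZ K}I_K$ is generated by the elements $g-1$, with $g$ in any generating set of $K$. A \emph{derivation} is a map $\delta:G\to M$ to a $G$-module such that $\delta(gg')=\delta(g)+g\delta(g')$. Derivations correspond to module maps $I_G\to M$.

\begin{lem}\label{lem:hnn}
Let $V$ have a presentation with $d$ generators and $r$ relators, let $K\leq V$, and let $G=\langle V,s\mid [s,K]=1\rangle$. The relation module of $G$ on these $d+1$ generators is generated by $r+\mu(\ZZ V I_K)$ elements.
\end{lem}

\begin{proof}
Let $N=\ker(V*\langle s\rangle\to G)$. The quotient of the relation module by the submodule generated by the relators of $V$ is $N_\ab$. The map $K\to N_\ab$, $g\mapsto sgs^{-1}g^{-1}$, is a derivation, so it induces a $V$-linear map $\ZZ V I_K\to N_\ab$. The image of this map generates $N_\ab$ as a $G$-module.
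\end{proof}

For $K\leq G$ put $Q(G,K)=I_G/\ZZ G\, I_K$. This module is generated by the values of the \emph{universal derivation} $g\mapsto g-1$, which vanishes on $K$. Any derivation $\delta$ that vanishes on $K$ satisfies
\begin{equation}\label{eq:conj}
\lambda\,\delta(g)=\delta(\lambda g\lambda^{-1})\qquad(\lambda\in K,\ g\in G).
\end{equation}
A quotient $M$ of a direct power $Q(G,K)^j$ comes with $j$ \emph{coordinate derivations} $G\to M$, and $M=0$ if all of them vanish.

\subsection{The groups $G_m$}\label{sec:groups}
Fix $h\geq2$ and set
$$
n=4h+4,\qquad \kappa=h^4,\qquad q=2^\kappa,\qquad A=\FF_q[x^{\pm1}],\qquad S=\SL_n(A).
$$
Let $\varphi$ be the injective endomorphism of $S$ that squares every entry. Define
$$
H=\langle S,t\mid tgt^{-1}=\varphi(g),\ g\in S\rangle,\qquad \Lambda=\langle \SL_n(\FF_q),t\rangle\leq H,
$$
$$
U=\langle H,u\mid [u,\Lambda]=1\rangle .
$$
We will use two known results.
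\begin{enumerate}[label=(\alph*)]
\item For $n\geq3$ and $q\geq4$, the group $\SL_n(\FF_q[x^{\pm1}])$ has a presentation with $2$ generators and at most $72$ relators \cite[Theorem~1.3]{CKR}.
\item A group with $d$ generators and $r$ relators is the quotient, by a $2$-generated normal subgroup, of a group having a $C'(1/6)$ presentation with $d+2$ generators and $r+4d$ relators, none of which is a proper power~\cite{Rips}.
\end{enumerate}
By (a), $H$ has a presentation with $3$ generators and at most $74$ relators. Since $\SL_n(\FF_q)$ is $2$-generated, $\Lambda$ is $3$-generated. So $U$ has a presentation with $4$ generators and at most $77$ relators. Let $\Gamma\to U$ be given by (b). Then $\Gamma$ has $6$ generators and at most $93$ relators. It is torsion-free and hyperbolic, and its presentation complex is aspherical. A subgroup of finite index of $\Gamma$ embeds in a right-angled Artin group by \cite{Wise,Agol,HW}.

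Let $\theta,\tau:U\to\ZZ$ be the exponent sums of $u$ and $t$ respectively. We use the same letters for the induced characters of $\Gamma$. Write $F_2=\langle v,s\rangle$ and define $\chi:\Gamma\times F_2\to\ZZ$ by $\chi|_\Gamma=\theta$, $\chi(v)=1$ and $\chi(s)=0$. For $m\geq1$ put
$$
G_m=\chi^{-1}(m\ZZ),\qquad \Gamma_m=\Gamma\cap G_m,\qquad V=(\Gamma\times\langle v\rangle)\cap G_m .
$$
The homomorphism $\sigma:\Gamma\to V$, $g\mapsto gv^{-\theta(g)}$, is the identity on $\ker\theta$, and $V=\sigma(\Gamma)\times\langle v^m\rangle\cong\Gamma\times\ZZ$.

\begin{lem}\label{lem:structure}
One has $G_m=\langle V,s\mid[s,\Gamma_m]=1\rangle$. Moreover, $G_m$ contains $\Gamma_m\times F_{m+1}$ with index $m$.
\end{lem}

\begin{proof}
View $F_2$ as the HNN extension of $\langle v\rangle$ over the trivial group. Since $G_m$ maps onto $F_2$, it acts on the Bass--Serre tree with one orbit of vertices and one orbit of edges. The stabilizers are $V$ and $\Gamma_m$, and the stable letter $s$ centralizes $\Gamma_m$. For the second claim, $F_2\cap G_m$ is free of rank $m+1$, and its product with $\Gamma_m$ has index $m^2$ in $\Gamma\times F_2$.
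\end{proof}

\section{On the relation module of $G_m$}\label{sec:upper}
The point of this section is that a very large power of $Q(H,\Lambda)$ needs only six generators.

We write $e_{ij}(a)$ for elementary matrices and $e_{ij}=e_{ij}(1)$. For a derivation $\delta$ we abbreviate $\delta_{ij}(a)=\delta(e_{ij}(a))$. Since the characteristic is $2$, permutation matrices lie in $\SL_n(\FF_q)$. If $\delta$ vanishes on the constant matrices, then~\eqref{eq:conj} gives, for distinct indices $i,j,k,l$ and $c\in\FF_q$,
\begin{equation}\label{eq:move}
\begin{aligned}
(e_{ki}(c)-1)\,\delta_{ij}(a)&=e_{ij}(a)\,\delta_{kj}(ca),\\
(e_{jl}(c)-1)\,\delta_{ij}(a)&=e_{ij}(a)\,\delta_{il}(ca).
\end{aligned}
\end{equation}

\subsection{Diagonal blocks}
For $\Omega\subset\{1,\dots,n\}$, let $\SL_\Omega(A)\leq S$ be the corresponding diagonal block. The ring $A$ is Euclidean. So if $|\Omega|\geq3$, this block is generated by $\SL_\Omega(\FF_q)$ and $e_{kl}(x^{\pm1})$, for any fixed $k\neq l$ in $\Omega$. Put $Q_\Omega=Q(\SL_\Omega(A),\SL_\Omega(\FF_q))$.

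\begin{lem}\label{lem:block}
If $|\Omega|=2h+2$, then $\mu(Q_\Omega^{h^2})\leq2$.
\end{lem}

\begin{proof}
Write $\Omega=I\sqcup J\sqcup\{k,l\}$ with $|I|=|J|=h$, and index the copies of $Q_\Omega$ by $I\times J$. Let $M$ be the quotient of $Q_\Omega^{I\times J}$ by the two elements $(e_{ij}(a)-1)_{(i,j)}$ with $a=x^{\pm1}$. Its coordinate derivations $\delta^{ij}$ satisfy
$$
\sum_{(i,j)\in I\times J}\delta^{ij}_{ij}(a)=0\qquad(a=x^{\pm1}).
$$
Fix $(i,j)$ and $a$, put $\delta=\delta^{ij}$, and apply the commuting operators $e_{ki}-1$ and $e_{jl}-1$ to this sum. By~\eqref{eq:conj}, the first kills the terms whose first index is not $i$, and the second kills those whose second index is not $j$. By~\eqref{eq:move} we are left with
$$
(e_{jl}-1)\,e_{ij}(a)\,w=0,\qquad\text{where } w=\delta_{kj}(a).
$$
Hence the stabilizer of $w$ contains $e_{ij}(a)^{-1}e_{jl}e_{ij}(a)=e_{il}(a)e_{jl}$.

Choose $i'\in I\setminus\{i\}$. The stabilizer also contains $e_{i'i}$ and the transposition $(i\,i')$, because these constant matrices commute with $e_{kj}(a)$. Conjugating $e_{il}(a)e_{jl}$ by $e_{i'i}$ multiplies it by $e_{i'l}(a)$. So the stabilizer contains $e_{i'l}(a)$, then $e_{il}(a)$, and then $e_{jl}$. By~\eqref{eq:move},
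$$
0=(e_{jl}-1)\,\delta_{kj}(a)=e_{kj}(a)\,\delta_{kl}(a).
$$
Thus $\delta$ vanishes on a generating set of $\SL_\Omega(A)$. As $(i,j)$ was arbitrary, $M=0$.
\end{proof}

\subsection{Powers of $Q(H,\Lambda)$}
Put $Q=Q(H,\Lambda)$, with universal derivation $\delta$. Split $\{1,\dots,n\}$ into two sets $\Omega_1,\Omega_2$ of size $2h+2$, and let $W_i=\SL_{\Omega_i}(A)$. Let $Q'\subset Q$ be the submodule generated by the elements $(g_1-1)\delta(g_2)$ with $g_i\in W_i$.

\begin{lem}\label{lem:sub}
$\mu\big((Q')^\kappa\big)\leq4$.
\end{lem}

\begin{proof}
Since $W_1$ and $W_2$ commute, multiplication in $\ZZ H$ induces a $(W_1\times W_2)$-linear map $Q_{\Omega_1}\otimes_\ZZ Q_{\Omega_2}\to Q$. Its image generates $Q'$ as an $H$-module. By Lemma~\ref{lem:block}, the module
$(Q_{\Omega_1}\otimes Q_{\Omega_2})^{h^4}\cong Q_{\Omega_1}^{h^2}\otimes Q_{\Omega_2}^{h^2}$
is generated by four elements.
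\end{proof}

\begin{lem}\label{lem:identities}
The following identities hold in $Q/Q'$, for distinct $i,j,k$, for $a,b\in A$, and for $c\in\FF_q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\delta_{ij}(a+b)=\delta_{ij}(a)+\delta_{ij}(b)$ and $(e_{ki}(c)-1)\,\delta_{ij}(a)=\delta_{kj}(ca)$.
\item $\delta_{13}(ca^2)=(e_{12}(a)-1)\,\delta_{23}(ca)-(e_{23}(a)-1)\,\delta_{12}(ca)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first claim that, in $Q/Q'$,
\begin{equation}\label{eq:fixed}
e_{kl}(b)\ \text{ fixes }\ \delta_{ij}(a)\quad\text{whenever } k\neq j\text{ and }l\neq i.
\end{equation}
For constant $b$ this follows from~\eqref{eq:conj}. For four distinct indices it follows from the definition of $Q'$, after applying a permutation matrix. The remaining cases follow from the formulas
$$
e_{il}(b)=[e_{ik},e_{kl}(b)],\qquad e_{kj}(b)=[e_{kl}(b),e_{lj}],\qquad e_{ij}(b)=[e_{il}(b),e_{lj}],
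$$
in which $i,j,k,l$ are distinct. Part (i) is now a consequence of~\eqref{eq:move} and~\eqref{eq:fixed}.

For (ii), apply $\delta$ to $e_{12}(a)e_{23}(b)=e_{13}(ab)e_{23}(b)e_{12}(a)$. Using~\eqref{eq:fixed} we get
\begin{equation}\label{eq:leibniz}
\delta_{13}(ab)=(e_{12}(a)-1)\,\delta_{23}(b)-(e_{23}(b)-1)\,\delta_{12}(a).
\end{equation}
Next let $w=\delta_{43}(b)$, so that $e_{24}(c)w=w+\delta_{23}(cb)$ by (i). The matrix $e_{12}(a)$ fixes $w$, and $e_{14}(ac)$ fixes $\delta_{23}(cb)$. Since $e_{12}(a)e_{24}(c)=e_{14}(ac)e_{24}(c)e_{12}(a)$, we obtain
$$
(e_{12}(a)-1)\,\delta_{23}(cb)=(e_{14}(ac)-1)\,e_{24}(c)\,w=(e_{14}(ac)-1)\,w.
$$
The last term depends on $a$ and $c$ only through $ac$. Therefore
$$(e_{12}(ca)-1)\,\delta_{23}(b)=(e_{12}(a)-1)\,\delta_{23}(cb),$$
and (ii) follows from~\eqref{eq:leibniz} applied to the pair $(ca,a)$.
\end{proof}

\begin{prop}\label{prop:six}
$\mu(Q^\kappa)\leq6$.
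\end{prop}

\begin{proof}
By Lemma~\ref{lem:sub} it is enough to show that $(Q/Q')^\kappa$ is generated by two elements. Let $\omega=(\omega_1,\dots,\omega_\kappa)$ be a basis of $\FF_q$ over $\FF_2$. Let $M$ be the quotient of $(Q/Q')^\kappa$ by the two elements $(\delta_{12}(\omega_\nu a))_\nu$ with $a=x^{\pm1}$, and let $\delta^1,\dots,\delta^\kappa$ be its coordinate derivations. For $a=x^{\pm1}$ consider
$$
C_a=\Big\{c\in\FF_q^\kappa:\ \sum_\nu\delta^\nu_{ij}(c_\nu a)=0\Big\}.
$$
Applying permutation matrices shows that $C_a$ does not depend on the pair $(i,j)$. By Lemma~\ref{lem:identities}(i) it is an $\FF_q$-subspace, and it contains $\omega$.

If $c\in C_a$, then Lemma~\ref{lem:identities}(ii) gives $\sum_\nu\delta^\nu_{13}(c_\nu a^2)=0$. Since $t\in\Lambda$, we have $t\,\delta^\nu_{13}(b)=\delta^\nu_{13}(b^2)$ by~\eqref{eq:conj}. Applying $t^{-1}$ therefore shows that $(c_\nu^{1/2})_\nu\in C_a$. So $C_a$ contains all Galois conjugates of $\omega$. These are the rows of an invertible Moore matrix, hence $C_a=\FF_q^\kappa$.

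Thus every $\delta^\nu$ vanishes on $e_{12}(x^{\pm1})$ and on $\Lambda$. These generate $H$, so $M=0$.
\end{proof}

\subsection{The upper bound}

\begin{teo}\label{teo:upper}
The group $G_m$ has $8$ generators for which the relation module is generated by $105+6\lceil m/\kappa\rceil$ elements.
\end{teo}

\begin{proof}
The group $V\cong\Gamma\times\ZZ$ has a presentation with $7$ generators and at most $99$ relators. By Lemmas~\ref{lem:hnn} and~\ref{lem:structure}, it suffices to prove that $\mu(\ZZ V I_{\Gamma_m})\leq6+6\lceil m/\kappa\rceil$.

Let $U'\leq U$ be generated by the subgroups $u^iHu^{-i}$ with $0\leq i<m$. Then
$$\ZZ U I_{U'}=\sum_{0\leq i<m}\ZZ U I_H\,u^{-i}.$$
Since $u$ centralizes $\Lambda$, we have $\ZZ U I_\Lambda u^{-i}=\ZZ U I_\Lambda$. So the rule $(y_i)\mapsto\sum y_iu^{-i}$ defines an epimorphism
$$
(\ZZ U\otimes_{\ZZ H}Q)^m=(\ZZ U I_H/\ZZ U I_\Lambda)^m\longrightarrow \ZZ U I_{U'}/\ZZ U I_\Lambda .
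$$
By Proposition~\ref{prop:six}, $\mu(\ZZ U I_{U'})\leq3+6\lceil m/\kappa\rceil$.

Let $\Gamma'$ be the preimage of $U'$ in $\Gamma$. The kernel of $\ZZ\Gamma\to\ZZ U$ is generated by two elements as a left ideal, so $\mu(\ZZ\Gamma I_{\Gamma'})\leq5+6\lceil m/\kappa\rceil$. As $\sigma$ is the identity on $\Gamma'$, the same bound holds for $\ZZ V I_{\Gamma'}$. Finally, $\Gamma_m$ is generated by $\Gamma'$ and one lift of $u^m$.
\end{proof}

\section{On the number of equations of a subshift over a free group}\label{sec:krull}
This section is commutative algebra and is independent of the previous ones.

\subsection{The Koszul filtration}
Let $(P,\fm)$ be a regular local ring of dimension $a$, with residue field $L$ and regular system of parameters $y_1,\dots,y_a$. Let $g=(g_1,\dots,g_N)$ generate an $\fm$-primary ideal. Consider the Koszul complex $C=K(g)\otimes_P K(y)$. It is the exterior $P$-algebra on generators $\varepsilon_1,\dots,\varepsilon_N,\eta_1,\dots,\eta_a$ of degree one, with $d\varepsilon_i=g_i$ and $d\eta_j=y_j$.

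Since $K(y)$ resolves $L$, reduction modulo $\fm$ and the $\eta_j$ identifies $H_*(C)$ with the exterior $L$-algebra
$$
E=E(g)=\textstyle\bigwedge_L(\varepsilon_1,\dots,\varepsilon_N)=E^0\oplus\dots\oplus E^N .
$$

\begin{dfn}
Let $\cF_bC$ be the subcomplex spanned by the monomials with at most $b$ factors $\eta_j$. The \emph{Koszul filtration} of $E$ is given by the images $\cF_bE$ of $H_*(\cF_bC)$ in $E$.
\end{dfn}

Thus $0=\cF_{-1}E\subset\cF_0E\subset\dots\subset\cF_aE=E$ is a chain of graded $L$-subspaces.

\begin{lem}\label{lem:koszul}\mbox{}
\begin{enumerate}[label=\textup{(\roman*)}]
\item One has $\cF_bE\cdot\cF_{b'}E\subset\cF_{b+b'}E$ and $E^j\subset\cF_jE$. If $\sum p_ig_i=0$ with $p_i\in P$, then $\sum\bar p_i\varepsilon_i\in\cF_0E$.
\item Let $\alpha:P\to P'$ be a local homomorphism of regular local rings inducing the identity on the residue field $L$. Let $g'$ generate an ideal primary to the maximal ideal of $P'$ and contain $\alpha(g)$ as a subtuple. Then the inclusion $E(g)\to E(g')$ preserves the filtrations.
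\item One has $\cF_{a-1}E^N=0$. For the product pairing $E^j\times E^{N-j}\to E^N$, the orthogonal of $\cF_bE^j$ is $\cF_{a-1-b}E^{N-j}$.
\item In the graded tensor product $E\otimes_LE$,
$$\prod_{i=1}^N(\varepsilon_i\otimes1-1\otimes\varepsilon_i)\ \in\ \sum_b\cF_bE\otimes\cF_{a-b}E .$$
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) is immediate from the definition.

For (ii), write $\alpha(y_j)=\sum_l p_{jl}y'_l$. Send $\eta_j$ to $\sum_l p_{jl}\eta'_l$ and each $\varepsilon_i$ to the corresponding generator of $C'$. This extends $\alpha$ to a filtered map of differential graded rings $C\to C'$, which induces the inclusion on homology.

For (iii), recall that on modules of finite length $\mathrm{Ext}^i_P(-,P)$ vanishes for $i\neq a$, while $\mathrm{Ext}^a_P(-,P)$ is exact and preserves length. So if $B$ is a bounded complex of finitely generated free modules with homology of finite length, there is a natural isomorphism
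$$H^{j+a}(\mathrm{Hom}_P(B,P))\cong\mathrm{Ext}^a_P(H_j(B),P).$$
This applies to $C$ and $C/\cF_bC$, which are iterated extensions of shifts of $K(g)$.

The product pairing with values in $C_{N+a}=P$ is perfect, and it is compatible with the differential up to sign. Up to a shift by $N+a$, it identifies the inclusion $\cF_{a-1-b}C\to C$ with the $P$-dual of the projection $C\to C/\cF_bC$. Hence the images of
$$H_{N-j}(\cF_{a-1-b}C)\to H_{N-j}(C)\quad\text{and}\quad H_j(C)\to H_j(C/\cF_bC)$$
have the same length. In other words,
\begin{equation}\label{eq:count}
\dim\cF_{a-1-b}E^{N-j}=\dim E^j-\dim\cF_bE^j .
\end{equation}
Taking $j=b=0$ gives $\cF_{a-1}E^N=0$. By (i), the spaces $\cF_bE^j$ and $\cF_{a-1-b}E^{N-j}$ are therefore orthogonal, and~\eqref{eq:count} finishes the proof of (iii).

For (iv), the component of the product in $E^j\otimes E^{N-j}$ is, up to sign, the canonical element $\sum_\lambda w_\lambda\otimes w_\lambda^*$ of the pairing. Here $(w_\lambda)$ is any basis of $E^j$ and $(w^*_\lambda)$ is the dual basis. Choose $(w_\lambda)$ adapted to the filtration. If $w_\lambda\in\cF_bE\setminus\cF_{b-1}E$, then $w_\lambda^*$ is orthogonal to $\cF_{b-1}E^j$. So $w^*_\lambda\in\cF_{a-b}E$ by (iii).
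\end{proof}

\subsection{A variant of Krull's height theorem}
In the next statement the homomorphisms need not agree on any coefficient field. This is essential for the application.

\begin{prop}\label{prop:krull}
Let $(P,\fm)$ and $P_1,\dots,P_\ell$ be regular local rings with residue field $L$. Let $\alpha_s,\beta_s:P_s\to P$ be local homomorphisms inducing the identity on $L$. Let $\fa_s\subset P_s$ and $\fb\subset P$ be ideals primary to the maximal ideals, with $\alpha_s(\fa_s),\beta_s(\fa_s)\subset\fb$. Let $c$ be the dimension of the quotient of $\fb/\fm\fb$ by the $L$-span of all $\alpha_s(g)-\beta_s(g)$, where $g\in\fa_s$ and $1\leq s\leq\ell$. Then
$$
c\ \geq\ \dim P-\sum_{s=1}^\ell\dim P_s .
$$
\end{prop}

\begin{proof}
Choose generators $g_{s,i}$ of each $\fa_s$. Let $g'$ be a generating tuple of $\fb$ in which all the $\alpha_s(g_{s,i})$ and $\beta_s(g_{s,i})$ occur, in separate positions. Denote the corresponding generators of $E=E(g')$ by $\varepsilon^\alpha_{s,i}$ and $\varepsilon^\beta_{s,i}$. By parts (iv), (ii) and (i) of Lemma~\ref{lem:koszul},
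\begin{equation}\label{eq:diagonal}
\prod_i(\varepsilon^\alpha_{s,i}-\varepsilon^\beta_{s,i})\in\cF_{\dim P_s}E\qquad\text{for each }s.
\end{equation}
The kernel $\Sigma$ of the surjection $E^1\to\fb/\fm\fb$ consists of the reductions of the syzygies of $g'$. So $\Sigma\subset\cF_0E$.

The differences $\varepsilon^\alpha_{s,i}-\varepsilon^\beta_{s,i}$ are linearly independent. Together with $\Sigma$ they span a subspace of codimension $c$ in $E^1$. Complete them to a basis of $E^1$ using elements of $\Sigma$ and $c$ further elements, which lie in $\cF_1E$. The product of this basis is a non-zero element of top degree. By~\eqref{eq:diagonal} it lies in $\cF_bE$ for $b=c+\sum_s\dim P_s$. Lemma~\ref{lem:koszul}(iii) now gives $b\geq\dim P$.
\end{proof}

\subsection{Equations for constant configurations}
Let $\KK$ be an uncountable algebraically closed field, let $Y$ be a smooth irreducible affine variety over $\KK$, and let $F=F_\ell$ with $\ell\geq1$. A \emph{configuration} is a map $z:F\to Y$. Let $\KK[Y^F]$ be the union of the coordinate rings $\KK[Y^B]$ over the finite subsets $B\subset F$. The group $F$ acts on it by $(\gamma f)(z)=f(z(\gamma\,\cdot))$.

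\begin{teo}\label{teo:shift}
Let $Z\subset Y$ be closed and non-empty, and let $f_1,\dots,f_c\in\KK[Y^F]$. Assume that the common zeros of all the translates $\gamma f_\nu$ are exactly the constant configurations with value in $Z$. Then
$$
c\ \geq\ \dim Y+(\ell-1)\dim Z .
$$
\end{teo}

\begin{proof}
Put $a=\dim Y$ and $D=\dim Z$, and let $Z_0$ be a component of $Z$ of dimension $D$. For a finite non-empty $B\subset F$, let $O_B$ be the local ring of $Y^B$ at the generic point of the diagonal copy of $Z_0$. It is regular of dimension $a|B|-D$, with residue field $L=\KK(Z_0)$. The inclusions $O_B\subset O_{B'}$ and the translations $\gamma:O_B\to O_{\gamma B}$ are local and induce the identity on $L$.

Let $J$ be the ideal of $\bigcup_BO_B$ generated by all the $\gamma f_\nu$. The Nullstellensatz holds for the countably generated algebra $\KK[Y^F]$, because $\KK$ is uncountable. So every function on $Y^B$ that vanishes on the diagonal copy of $Z$ has a power in $J$. These functions generate the maximal ideal of $O_B$, and $J$ is a proper ideal. Hence $J\cap O_B$ is primary to the maximal ideal.

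Consider the Cayley tree of $F$, with edges $\{\gamma,\gamma s\}$ for $s$ in a fixed basis. Let $B_i$ be its ball of radius $i$ about $1$. Choose $i\geq1$ such that all the $f_\nu$ lie in $\KK[Y^{B_i}]$, and put $\fc=J\cap O_{B_i}$. Since $\fc$ is finitely generated, there is $j\geq1$ such that, for $B=B_{i+j}$,
\begin{equation}\label{eq:window}
\fc\ \subset\ \sum_{\gamma\in B_j}\sum_\nu(\gamma f_\nu)\,O_B .
\end{equation}

For a finite subtree $T$, let $\fc_T$ be the ideal of $O_{TB_i}$ generated by the $\gamma\fc$ with $\gamma\in T$. The maximal ideal of $O_{TB_i}$ is generated by the equations of $Z_0$ at one vertex and by the differences of coordinates along the edges of the tree $TB_i$. Each of these edges lies in a ball $\gamma B_i$ with $\gamma\in T$. So $\fc_T$ is primary to the maximal ideal.

For each basis element $s$, let $T_s=B_j\cap sB_j=B_{j-1}\cup sB_{j-1}$. Then $T_sB_i=B\cap sB$. We apply Proposition~\ref{prop:krull} to
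$$
P=O_B,\qquad\fb=\fc_{B_j},\qquad P_s=O_{B\cap sB},\qquad\fa_s=\fc_{T_s},
$$
where $\alpha_s$ is the inclusion and $\beta_s$ is translation by $s^{-1}$.

Consider the quotient of $\fb/\fm\fb$ in that proposition. For $g\in\fc$, the elements $\gamma g$ and $s^{-1}\gamma g$ have the same class whenever $\gamma$ and $s^{-1}\gamma$ both lie in $B_j$. Deleting initial letters one at a time, we see that $\gamma g$ and $g$ have the same class for all $\gamma\in B_j$. By~\eqref{eq:window}, the quotient is therefore spanned by $f_1,\dots,f_c$.

The pairs $\{\gamma,s^{-1}\gamma\}$ contained in $B$ are the edges of a tree with vertex set $B$. So $\sum_s|B\cap sB|=|B|-1$, and we conclude that
$$
c\ \geq\ (a|B|-D)-\sum_s\big(a|B\cap sB|-D\big)=a+(\ell-1)D. \qedhere
$$
\end{proof}

\section{Relators of $G_m$}\label{sec:main}
Let $\KK$ be an uncountable algebraically closed field of characteristic $p>0$. Let $\varphi$ be the automorphism of $\GL_n(\KK)$ that raises each entry to the $p$-th power, and put $\cG=\GL_n(\KK)\rtimes\langle\varphi\rangle$. In \S\ref{sec:semilinear}, both $p$ and $n$ are arbitrary.

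\subsection{Semilinear representations}\label{sec:semilinear}
Let $K$ be a group with a character $\tau:K\to\ZZ$ and a generating tuple $b=(b_1,\dots,b_k)$. Define
$$
Z_b=\{z\in\GL_n(\KK)^k:\ b_i\mapsto z_i\varphi^{\tau(b_i)}\text{ extends to a homomorphism }K\to\cG\}.
$$
A word on which $\tau$ vanishes evaluates to a product of matrices $\varphi^j(z_i)^{\pm1}$ with $j\in\ZZ$. After applying a large power of $\varphi$, its entries become regular functions of $z$. So each relator amounts to $n^2$ regular equations. In particular $Z_b$ is Zariski closed. It contains the point $(1,\dots,1)$.

\begin{teo}\label{teo:product}
If $K$ is finitely presented and $\ell\geq1$, then
$$
e(K\times F_\ell)\ \geq\ (\ell-1)\Big(\frac{\dim Z_b}{n^2}-1\Big).
$$
\end{teo}

\begin{proof}
Put $F=F_\ell$ and take any finite presentation of $K\times F$. Add as new generators a basis $s_1,\dots,s_\ell$ of $F$ and the entries of $b$, each with one defining relator. Then multiply each old generator by a word in the $s_i$ so that it lies in $K$. These moves do not change the number of relators minus the number of generators.

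Enlarging $b$ does not decrease $\dim Z_b$, because the new variety projects onto the old one. So we may assume that the presentation is
$$\langle s_1,\dots,s_\ell,b_1,\dots,b_k\mid w_1,\dots,w_r\rangle .$$

In the free group on these generators, the kernel $\Phi_0$ of the projection onto $F$ is free on the elements $\gamma b_i\gamma^{-1}$ with $\gamma\in F$. It maps onto $K$ by $\gamma b_i\gamma^{-1}\mapsto b_i$. The kernel of this map is normally generated in $\Phi_0$ by the elements $\gamma w_j\gamma^{-1}$.

Let $Y=\GL_n(\KK)^k$. A configuration $z:F\to Y$ defines a homomorphism
$$
\rho_z:\Phi_0\to\cG,\qquad\gamma b_i\gamma^{-1}\mapsto z(\gamma)_i\,\varphi^{\tau(b_i)} .
$$
As above, the conditions $\rho_z(w_j)=1$ amount to the vanishing of $rn^2$ elements of $\KK[Y^F]$. The conditions $\rho_z(\gamma w_j\gamma^{-1})=1$ amount to the vanishing of their translates. All of these hold exactly when $\rho_z$ factors through $K$, that is, when $z$ is constant with value in $Z_b$.

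Theorem~\ref{teo:shift} gives $rn^2\geq kn^2+(\ell-1)\dim Z_b$. This is the stated bound for $1-(k+\ell)+r$.
\end{proof}

\subsection{The main theorem}
We return to the groups of \S\ref{sec:groups}. From now on $p=2$, $n=4h+4$ and $\FF_q\subset\KK$.

\begin{lem}\label{lem:dimension}
For $K=\Gamma_m$ and the character $\tau$, there is a generating tuple $b$ with $\dim Z_b\geq m$.
\end{lem}

\begin{proof}
For $\xi\in\KK^\times$, evaluation at $x=\xi$ together with $t\mapsto\varphi$ defines a homomorphism $\rho_\xi:H\to\cG$. Its restriction to $\Lambda$ does not depend on $\xi$. So any $\xi_0,\dots,\xi_{m-1}\in\KK^\times$ determine a homomorphism $U\to\cG^m\rtimes\ZZ/m$, equal to $(\rho_{\xi_i})_i$ on $H$ and sending $u$ to a cyclic shift.

Restrict it to $\theta^{-1}(m\ZZ)$, project to the $0$-th factor $\cG$, and pull back to $\Gamma_m$. This gives a homomorphism $\Gamma_m\to\cG$ whose $\varphi$-exponent is $\tau$. For the appropriate direction of the shift, it sends a lift of $u^ie_{12}(x)u^{-i}$ to $e_{12}(\xi_i)$.

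Let $b$ contain these $m$ lifts. The $(1,2)$ entries of the corresponding matrices give a regular map $Z_b\to\KK^m$ whose image contains $(\KK^\times)^m$.
\end{proof}

\begin{teo}\label{teo:main}
Let $h\geq2$ and $m\geq1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The group $G_m$ has a finite $3$-dimensional classifying space, and a subgroup of finite index of $G_m$ embeds in a right-angled Artin group.
\item One can write $G_m=\Phi/R$, with $\Phi$ free of rank $8$ and
$$\mu(R_\ab)\leq105+6\lceil m/h^4\rceil .$$
\item Every presentation of $G_m$ with $d$ generators and $r$ relators satisfies
$$r-d\ \geq\ \frac{m}{16(h+1)^2}-2 .$$
\end{enumerate}
In particular, for every $N$ there is a group as in \textup{(i)}, on $8$ generators, whose relation module is generated by $111$ elements and all of whose finite presentations satisfy $r-d>N$.
\end{teo}

\begin{proof}
Part (i) holds for $\Gamma\times F_2$ by \S\ref{sec:groups}, and it passes to subgroups of finite index. Part (ii) is Theorem~\ref{teo:upper}. By~\eqref{eq:index}, Lemma~\ref{lem:structure}, Theorem~\ref{teo:product} and Lemma~\ref{lem:dimension},
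$$
m\,e(G_m)\ \geq\ e(\Gamma_m\times F_{m+1})\ \geq\ m\Big(\frac{m}{n^2}-1\Big),
$$
which is (iii). For the last statement, take $m=h^4$ with $h$ large.
\end{proof}

\subsection{Complexes of fixed Euler characteristic}
A finite connected $3$-complex $X$ satisfies Wall's condition $D(2)$ if its universal cover has trivial $H_3$ and $H^3(X;M)=0$ for every $\pi_1X$-module $M$, see~\cite{Wall}. The passage from relation modules to such complexes is standard, see~\cite{Harlander}.

\begin{cor}
For every $N$ there is a finite $3$-complex $X$ satisfying $D(2)$, with Euler characteristic $104$ and torsion-free fundamental group, such that every finite connected $2$-complex with the same fundamental group has Euler characteristic greater than $N$.
\end{cor}

\begin{proof}
Take $G=\Phi/R$ as in the last statement of Theorem~\ref{teo:main}. Choose $111$ elements of $R$ that generate $R_\ab$, and let $X_0$ be the presentation complex with these relators. The kernel of $\pi_1X_0\to G$ is perfect. It is finitely normally generated because $G$ is finitely presented.

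Let $X$ be the plus construction for this kernel, obtained by attaching equally many $2$-cells and $3$-cells. Then $\pi_1X=G$, and the inclusion $X_0\subset X$ induces isomorphisms in homology and cohomology with coefficients in any $G$-module. So $X$ satisfies $D(2)$. Its Euler characteristic is $1-8+111=104$, while $e(G)>N$.
\end{proof}

\begin{exam}
Theorem~\ref{teo:main} can be read in two ways.

For $m=h^4$, the space $H^2(G_m;M)$ is a quotient of $\mathrm{Hom}_{G_m}(R_\ab,M)$. So $\dim H^2(G_m;M)\leq111\dim M$ for every finite-dimensional module $M$ over any field, although the number of relators grows at least like $h^2/16$.

For fixed $h$, the theorem describes the cyclic covers of a single group. Take $h=11$, so that $n=48$ and $\kappa=14641$. The relation module of $G_m$ is generated by at most $6m/14641+111$ elements, whereas at least $m/2304+6$ relators are needed on the same eight generators. Since $6\cdot2304<14641$, the difference grows linearly with the degree $m$ of the cover. The ratio of the two slopes is $h^4/\big(96(h+1)^2\big)$, which is unbounded as $h$ grows.
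\end{exam}

\begin{thebibliography}{99}

\bibitem{Agol}
I.~Agol, \emph{The virtual Haken conjecture}, with an appendix by I.~Agol, D.~Groves and J.~Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem{BBMN}
L.~Bartholdi, M.R. Bridson, R.~Mikhailov, and J.~Nicholson, \emph{Two-generator presentations with a relation gap}, arXiv:2610.23637 (2026).

\bibitem{BB}
M.~Bestvina and N.~Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. \textbf{129} (1997), 445--470.

\bibitem{BCM}
R.~Blasco-Garc\'ia, J.I. Cogolludo-Agust\'in, and C.~Mart\'inez-P\'erez, \emph{Homology of even Artin kernels}, arXiv preprint (2021).

\bibitem{BS}
A.~Borisov and M.~Sapir, \emph{Polynomial maps over finite fields and residual finiteness of mapping tori of group endomorphisms}, Invent. Math. \textbf{160} (2005), 341--356.

\bibitem{Bowen}
L.~Bowen, \emph{A measure-conjugacy invariant for free group actions}, Ann. of Math. (2) \textbf{171} (2010), 1387--1400.

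\bibitem{BT}
M.R. Bridson and M.~Tweedale, \emph{Constructing presentations of subgroups of right-angled Artin groups}, Geom. Dedicata \textbf{169} (2014), 1--14; arXiv:0709.0690.

\bibitem{CKR}
I.~Capdeboscq, K.~Kirkina, and D.~Rumynin, \emph{Presentations of affine Kac--Moody groups}, Forum Math. Sigma \textbf{6} (2018); arXiv:1609.02464.

\bibitem{GKKL}
R.M. Guralnick, W.M. Kantor, M.~Kassabov, and A.~Lubotzky, \emph{Presentations of finite simple groups: a quantitative approach}, J. Amer. Math. Soc. \textbf{21} (2008), 711--774.

\bibitem{HW}
F.~Haglund and D.T. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. \textbf{17} (2008), 1551--1620.

\bibitem{Harlander}
J.~Harlander, \emph{On the relation gap and relation lifting problem}, Groups St Andrews 2013, London Math. Soc. Lecture Note Ser., vol. 422, Cambridge Univ. Press, 2015.

\bibitem{Ivanov}
S.V. Ivanov, \emph{A six-cell counterexample to Wall's $D(2)$ problem and its covers}, arXiv:2612.00660 (2026).

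\bibitem{OpenAI}
OpenAI, \emph{A counterexample to Wall's $D(2)$ problem}, preprint (2026), available at \texttt{github.com/openai/math}.

\bibitem{PS}
S.~Papadima and A.I. Suciu, \emph{Toric complexes and Artin kernels}, Adv. Math. \textbf{220} (2009), 441--477.

\bibitem{Rips}
E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem{Wall}
C.T.C. Wall, \emph{Finiteness conditions for CW-complexes}, Ann. of Math. (2) \textbf{81} (1965), 56--69.

\bibitem{Wiebe}
H.~Wiebe, \emph{\"Uber homologische Invarianten lokaler Ringe}, Math. Ann. \textbf{179} (1969), 257--274.

\bibitem{Wise}
D.T. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. \textbf{14} (2004), 150--214.

\end{thebibliography}

\end{document}
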